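\documentclass{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[a4paper]{geometry}
\usepackage{hyperref}
\setlist[enumerate,1]{itemsep=0pt,label=(\alph*)}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\Poiss}{Poiss}
\newcommand{\dtv}{\mathrm{d}_{\mathrm{TV}}}
\newcommand{\dL}{\mathrm{d}_{L^2}}
\newcommand{\kS}{\mathfrak{S}}
\newcommand{\kE}{\mathfrak{E}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\bbE}{\mathbb{E}}
\newcommand{\bbP}{\mathbb{P}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\title{Optimal character exponents and mixing for all conjugacy classes of symmetric groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

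\begin{document}
\maketitle

\begin{abstract}
Let $\sigma\in\kS_n$ have $f_i$ cycles of length $i$, and let $\alpha(\sigma)$ be the best exponent in a bound $|\ch^\lambda(\sigma)|\le d_\lambda^{\alpha}$ valid for all irreducible characters. We prove that $n^{\alpha(\sigma)}$ is within universal constant factors of $\max_i f_i^{1/i}$. We also find $\alpha(\sigma)$ exactly as soon as $f_1\ge(c_*+\varepsilon)\sqrt n$, where the constant $c_*=\sqrt{1+\sqrt2}$ is optimal. We deduce the total variation limit profile of the random walk generated by an arbitrary conjugacy class. This settles conjectures of Olesker-Taylor, Teyssier and Th\'evenin.
\end{abstract}

\tableofcontents

\section{Introduction}

Many questions about products of conjugacy classes in a finite group reduce to estimating a sum over its irreducible characters. The most convenient input for such sums is an exponential bound, which compares a character value to a power of the dimension. For symmetric groups, the best exponent in such a bound was known only for special cycle structures. We determine it for every permutation up to an error $O(1/\ln n)$, and exactly when there are enough fixed points.

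\subsection{Main results}

\subsubsection{Bounds on characters}

For $\lambda\vdash n$, write $\ch^\lambda$ for the corresponding irreducible character of $\kS_n$, $d_\lambda$ for its dimension, and $\chi^\lambda=\ch^\lambda/d_\lambda$. Let $f_i=f_i(\sigma)$ be the number of $i$-cycles of $\sigma$, and let $f=f_1$. We study
\[
\alpha(\sigma)=\min\{\alpha\ge0 : |\ch^\lambda(\sigma)|\le d_\lambda^{\alpha}\text{ for all }\lambda\vdash n\}.
\]

Roichman \cite{Roi} and M\"uller and Schlage-Puchta \cite{MSP} obtained bounds of the form
\begin{equation}\label{eq:q}
|\chi^\lambda(\sigma)|\le d_\lambda^{-q\frac{\ln(n/\max(f,1))}{\ln n}}
\end{equation}
with small constants $q>0$. Larsen and Shalev \cite{LS} proved that $\alpha(\sigma)\le E(\sigma)+o(1)$, where $E(\sigma)=\sum_i e_i/i$ and $n^{e_1+\dots+e_i}=\max(1,f_1+2f_2+\dots+if_i)$. Teyssier and Th\'evenin \cite{TT} reduced the error to $O(1/\ln n)$. Olesker-Taylor, Teyssier and Th\'evenin \cite{OTT} then proved \eqref{eq:q} with $q=1/2-o(1)$ for all $\sigma$, and with $q=1$ when $f\ge\delta n$, for fixed $\delta>0$ and large $n$. They conjectured that $q=1$ remains valid for $f=\omega(\sqrt n)$.

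More recently, Teyssier \cite[Section 2.1]{Tey26a} conjectured that for all $\sigma$ the sharp bound is governed by the first of the two quantities
\[
M(\sigma)=\max_{i\ge1}f_i^{1/i},\qquad G(\sigma)=\max\Bigl(1,\ \max_{i\ge2}f_i^{1/i}\Bigr).
\]
He proved this for diagrams with boundedly many boxes outside the first row. Our first result covers all diagrams, and comes with a matching lower bound for each permutation.

\begin{theorem}\label{thm:all}
There is a universal constant $C$ such that, for all $n\ge2$ and $\sigma\in\kS_n$,
\[
\tfrac12M(\sigma)\le n^{\alpha(\sigma)}\le C\,M(\sigma).
\]
In particular, $|\ch^\lambda(\sigma)|\le d_\lambda^{\ln(CM(\sigma))/\ln n}$ for every $\lambda\vdash n$.
\end{theorem}

One always has $\ln M(\sigma)/\ln n\le E(\sigma)$, and the gap can be of order one. For an involution with about $\sqrt n$ fixed points, the two sides tend to $1/2$ and $3/4$.

The representation $[n-1,1]$ shows that $\alpha(\sigma)\ge\ln(f-1)/\ln(n-1)$ when $f\ge2$. Our second result says that this is an equality when the fixed points dominate. Set
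\[
c_*=\sqrt{1+\sqrt2}=1.5537\ldots
\]

\begin{theorem}\label{thm:exact}
The identity
\begin{equation}\label{eq:exact}
\alpha(\sigma)=\frac{\ln(f-1)}{\ln(n-1)}
\end{equation}
holds, and hence so does $|\chi^\lambda(\sigma)|\le d_\lambda^{-\ln(n/f)/\ln n}$ for all $\lambda\vdash n$, in each of the following cases:
\begin{enumerate}
\item $f\ge K_0\,G(\sigma)$, where $K_0$ is a universal constant;
\item $f\ge(c_*+\varepsilon)\sqrt n$ and $n\ge n_0(\varepsilon)$, where $\varepsilon>0$ is arbitrary.
\end{enumerate}
The constant $c_*$ is optimal: if $0<x<c_*$, both conclusions fail for large $n$ for involutions with $(x+o(1))\sqrt n$ fixed points.
\end{theorem}

This proves the character conjecture of \cite{OTT}, with the exact exponent and the sharp threshold. Together, the two theorems give $n^{\alpha(\sigma)}\le\max(f,C\sqrt n)$ for all $\sigma$, which implies both bounds of \cite{OTT} quoted above. The counterexample in Theorem~\ref{thm:exact} also shows that the error $O(1/\ln n)$ in Theorem~\ref{thm:all} has the right order. We do not determine the best constant $C$.

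\subsubsection{Applications to mixing times}

Let $\cC$ be a non-trivial conjugacy class of $\kS_n$, and let $X_t=\sigma_t\cdots\sigma_1$, where the $\sigma_i$ are independent and uniform in $\cC$. Then $X_t$ lies in a fixed coset $\kE$ of the alternating group. Let $g$ be its density with respect to the uniform measure on $\kE$. With norms taken for that measure, set
\[
\dtv(\cC,t)=\tfrac12\|g-1\|_1,\qquad \dL(\cC,t)=\|g-1\|_2 .
\]
For $a\ge0$ and $b\in[0,1]$, let $\Pi_{a,b}$ be the law of the sequence $(Y_\ell)_{\ell\ge1}$ given by
\[
Y_\ell=\Poiss\Bigl(\frac{1-b^{2\ell}}{\ell}+ab^{\ell-1}\Bigr)+2\,\Poiss\Bigl(\frac{b^{2\ell}}{2\ell}\Bigr),
\]
where all Poisson variables are independent and $0^0=1$. Note that $\Pi_{0,0}$ is the limit law of the cycle counts of a uniform permutation.

\begin{theorem}\label{thm:mix}
Let $n\to\infty$ along any sequence of non-trivial classes $\cC=\cC_n$ and integers $t=t_n\ge0$ such that $a_n:=n(f/n)^t\to a\in[0,\infty]$.
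\begin{enumerate}
\item If $a=\infty$, then $\dtv(\cC,t)\to1$ and $\dL(\cC,t)\to\infty$.
\item If $a<\infty$ and $t\ge3$, then
\[
\dtv(\cC,t)\to\dtv\bigl(\Poiss(1+a),\Poiss(1)\bigr)\quad\text{and}\quad\dL(\cC,t)^2\to e^{a^2}-1 .
\]
\item If $a<\infty$, $t=2$ and $2f_2/n\to b$, then $\dtv(\cC,2)\to\dtv(\Pi_{a,b},\Pi_{0,0})$.
\end{enumerate}
\end{theorem}

Up to extracting subsequences, this gives the limit of the total variation distance for every class and every time $t\ge2$.

\begin{corollary}\label{cor:mix}
\begin{enumerate}
\item Fix $\varepsilon\in(0,1)$ and let $t_\cC=\ln n/\ln(n/f)$. Uniformly over non-trivial classes with $f\ge\sqrt n$, the distances $\dtv$ and $\dL$ tend to $1$ and $\infty$ at time $\lfloor(1-\varepsilon)t_\cC\rfloor$, and both tend to $0$ at time $\lceil(1+\varepsilon)t_\cC\rceil$.
\item We have $\dtv(\cC,2)\to0$ if and only if $f_1=o(\sqrt n)$ and $f_2=o(n)$.
\end{enumerate}
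\end{corollary}

Part (a) contains the cutoff conjecture of \cite{OTT}. Part (b) was conjectured in \cite[Section 1.3]{TT}.

\subsection{Additional background and related results}

Cutoff was proved for transpositions by Diaconis and Shahshahani \cite{DS}, for cycles of length $o(n)$ by Hough \cite{Hou}, for classes of support size $o(n)$ by Berestycki and \c{S}eng\"ul \cite{BS}, and for $f\ge\delta n$ in \cite{OTT}. For $f=o(n)$, it was obtained in \cite{TT} when the shortest non-trivial cycle has diverging length. That paper also proves Corollary~\ref{cor:mix}(b) for classes without fixed points.

The Poisson profile was found for transpositions in \cite{Tey20}, for cycles of length $o(n)$ in \cite{NOT}, and for $f\ge\delta n$ in \cite{Tey26a}. For $f=\omega(\sqrt n)$, \cite{Tey26a} finds the limit law of the number of fixed points of $X_t$. Short cycles in a product of two invariant permutations were studied in \cite{BG,KM}.

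Another family of character bounds is expressed through the shape of $\lambda$ and the transposition length of $\sigma$, and is strongest for thick diagrams. See \cite{FS}, and the recent proof of the Moore--Russell conjecture in \cite{Tey26b}. Hypercontractivity gives bounds in terms of the number of cycles \cite{LM}.

\subsection{General strategy}

Giambelli's formula bounds a character by a generating function with one variable for each arm and each leg of the diagram. We evaluate it at a suitable power of the normalized arm and leg lengths. Long cycles then cost nothing, and short cycles cost a bounded factor per unit of $\ln d_\lambda/\ln n$. This proves Theorem~\ref{thm:all} (Section~\ref{s:high}).

To remove the constant $C$, we treat diagrams with a very long first row separately (Section~\ref{s:low}). We also pass from permutations with few fixed points to those with many by running the random walk (Section~\ref{s:boot}). This bootstrapping idea comes from \cite{MSP,LT,OTT}. At the scale $f\asymp\sqrt n$ we use the Fomin--Lulov bound for large levels, and a new inequality on hook products, which produces $c_*$, for bounded levels (Section~\ref{s:crit}). The proofs do not use the results of \cite{LS,TT,OTT}.

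\subsection{Notation}

Transposing $\lambda$ changes $\ch^\lambda(\sigma)$ at most by a sign. Unless we sum over all diagrams, we therefore assume $\lambda_1\ge\lambda_1'$. We set
\[
r=n-\lambda_1\quad\text{(the \emph{level})},\qquad L=\frac{\ln d_\lambda}{\ln n},\qquad k=n-f .
\]
Thus $x^L=d_\lambda^{\ln x/\ln n}$ for $x>0$. We write $\lambda=[n-r,\nu]$, where $\nu\vdash r$ is $\lambda$ without its first row. The product of the hook lengths of $\nu$ is $H_\nu=r!/d_\nu$.

The diagonal length of $\lambda$ is $\delta$, and its Frobenius coordinates are $a_i=\lambda_i-i$ and $b_i=\lambda'_i-i$ for $i\le\delta$. We write $d_{\lambda/\mu}$ for the number of standard tableaux of a skew shape, and $x^{\downarrow j}=x(x-1)\cdots(x-j+1)$. The letters $C,c$ denote positive constants that may change from line to line. They are universal unless stated otherwise.

\section{Preliminaries}

We refer to \cite[Chapter I]{Mac} for the standard facts in this section.

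\subsection{Two determinantal formulas}

Under the Frobenius map, a product of symmetric functions corresponding to characters $\psi_i$ of $\kS_{n_i}$ corresponds to the induced character
\begin{equation}\label{eq:ind}
\sigma\mapsto\sum_{(A_i)}\prod_i\psi_i(\sigma|_{A_i}).
\end{equation}
The sum is over ordered partitions of $\{1,\dots,n\}$ into $\sigma$-invariant sets with $|A_i|=n_i$.

Giambelli's formula states that $s_\lambda=\det(s_{(a_i|b_j)})_{i,j\le\delta}$, where $(a|b)=[a+1,1^b]$. With the Cauchy determinant it gives
\begin{equation}\label{eq:dim}
d_\lambda=\frac{n!}{\prod_ia_i!\,b_i!}\cdot\frac{\prod_{i<j}(a_i-a_j)(b_i-b_j)}{\prod_{i,j}(a_i+b_j+1)}.
\end{equation}

Expanding the Jacobi--Trudi determinant along its first row gives the character polynomial formula
\begin{equation}\label{eq:row}
\ch^{[n-r,\nu]}(\sigma)=\sum_{j=0}^r(-1)^j\sum_{\substack{\sigma(A)=A\\|A|=r-j}}\ch^{\nu/[1^j]}(\sigma|_A).
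\end{equation}
Here $\ch^{\nu/[1^j]}$ is the sum of the $\ch^\zeta$ over all $\zeta$ obtained from $\nu$ by removing a vertical strip of size $j$. Its dimension is at most $d_\nu$.

\subsection{Some classical bounds}

Choosing which entries of a standard tableau lie outside the first row shows that
\begin{equation}\label{eq:dbounds}
\binom{n-r}{r}d_\nu\le d_{[n-r,\nu]}\le\binom nrd_\nu\le\frac{n^r}{\sqrt{r!}} .
\end{equation}
Hence $L\le r-\ln(r!)/(2\ln n)$, and $d_{[n-r,\nu]}\sim n^r/H_\nu$ for fixed $\nu$. We also use the inequality $d_\kappa d_{\xi/\kappa}\le d_\xi$ for $\kappa\subset\xi$. The number of diagrams of a given size with at most $r$ boxes outside the first row is $e^{O(\sqrt r)}$.

Finally, Fomin and Lulov \cite{FL} proved that for $\mu\vdash2m$ and the cycle type $2^m$,
\begin{equation}\label{eq:FL}
|\ch^\mu(2^m)|\le\frac{2^mm!}{\sqrt{(2m)!}}\sqrt{d_\mu}\le\sqrt{(2m+1)d_\mu}.
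\end{equation}

\section{Bounds for high-level representations}\label{s:high}

The bounds in this section hold at every level $r\ge1$, and improve as $r$ grows. Set
\[
(m_1,\dots,m_{2\delta})=(a_1+1,\dots,a_\delta+1,b_1,\dots,b_\delta).
\]
These numbers sum to $n$, and $m_1=\lambda_1$ is the largest. Define
\[
\cH=\sum_jm_j\ln\frac n{m_j},\qquad\Lambda=\frac{\cH}{\ln n},\qquad P(s)=\sum_j\Bigl(\frac{m_j}n\Bigr)^s\quad(s>0),
\]
where terms with $m_j=0$ are omitted.

\subsection{Dimensions and entropy}

The next lemma is a variant of the estimates on virtual degrees in \cite{LS,TT}. We include a proof of the form we need.

\begin{lemma}\label{lem:ent}
For $n$ larger than a universal constant and $r\ge1$,
\[
\cH\le\ln d_\lambda+CL,\qquad\Lambda\le2L,\qquad\delta^2\le CL,\qquad L\ge\frac{cr}{\ln(2r)} .
\]
\end{lemma}

\begin{proof}
For $j\ge2$ we have $m_j\le\min(r,n/2)$, and these $m_j$ sum to $r$. Treating $r\le\sqrt n$ and $r>\sqrt n$ separately gives $\Lambda\ge cr/\ln(2r)$.

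Let $V=\sum_{j\ge2}\delta\ln(1+m_j/\delta)$. The $j$-th term is at most $m_j$ if $m_j\le n^{9/10}$, and at most $\sqrt n\ln n$ otherwise. In both cases it is at most $Cm_j\ln(n/m_j)/\ln n$, so $V\le C\Lambda$. Since $b_i\ge\delta-i$ and $r\ge1$, we also have $V\ge\ln2\sum_{j\ge2}\min(m_j,\delta)\ge c\delta^2$. Thus $\delta^2\le C\Lambda$.

By \eqref{eq:dim}, $d_\lambda\ge\frac{n!}{\prod_jm_j!}\,T\,T'$, where
\[
T=\frac{(a_1+1)\prod_{j\ge2}(a_1-a_j)}{\prod_j(a_1+b_j+1)},\qquad
T'=\frac{\prod_{2\le i<j}(a_i-a_j)\prod_{i<j}(b_i-b_j)}{\prod_{i\ge2,\,j\ge1}(a_i+b_j+1)} .
\]
We bound the three factors in turn.

The ratio $m!/(m/e)^m$ is increasing in $m$ and is at most $e(1+m)$. Hence the multinomial coefficient is at least $e^{\cH-2\delta-V}$.

Since $a_1-a_j\ge n-2r$, we have $T\ge2^{-\delta}$ if $r\le n/4$. If $r>n/4$, then $T\ge n^{-\delta}$ and $\delta\ln n\le\sqrt n\ln n\le C\Lambda$.

Using $i!\ge\delta^ie^{-\delta}$, the numerator of $T'$ is at least
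\[
\prod_{i=0}^{\delta-2}i!\prod_{i=0}^{\delta-1}i!\ge\delta^{(\delta-1)^2}e^{-2\delta^2}.
\]
Using $x+y\le\delta(1+x/\delta)(1+y/\delta)$, its denominator is at most $\delta^{\delta(\delta-1)}e^V$. So $T'\ge e^{-3\delta^2-V}$.

Altogether $\ln d_\lambda\ge\cH-C\Lambda=\Lambda(\ln n-C)$. For large $n$ this gives $\Lambda\le2L$, and all the claims follow.
\end{proof}

\begin{lemma}\label{lem:P}
Under the same assumptions, for $0<s\le1$,
\[
P(s)\le1+n^{-s}L\,\min\bigl(2,\ Cr^{-(1-s)/8}\bigr).
\]
\end{lemma}

\begin{proof}
With $v=1-s$, we have $n^s(P(s)-1)=\sum_jm_j(m_j^{-v}-n^{-v})$. The function $x\mapsto n^{-vx}-n^{-v}$ is convex, is at most $1$ at $x=0$, and vanishes at $x=1$. Therefore
\begin{equation}\label{eq:convex}
m^{-v}-n^{-v}\le\frac{\ln(n/m)}{\ln n}\qquad(1\le m\le n,\ v\ge0),
\end{equation}
and the sum is at most $\Lambda\le2L$.

Next, factor $m^{-v}-n^{-v}$ as a difference of squares and apply \eqref{eq:convex} with $v/2$. This gains a factor $2m^{-v/2}$, so the terms with $m_j\ge r^{1/4}$ contribute at most $2r^{-v/8}\Lambda$. Each value occurs at most twice among the $m_j$, so the other terms contribute at most $2\sqrt r\le Cr^{-1/8}L$.
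\end{proof}

\subsection{A generating function bound}

\begin{lemma}\label{lem:gf}
For all $z_1,\dots,z_{2\delta}\ge0$ and $\sigma\in\kS_n$,
\[
|\ch^\lambda(\sigma)|\prod_jz_j^{m_j}\le\delta!\,\prod_{\ell\ge1}\Bigl(\sum_jz_j^\ell\Bigr)^{f_\ell}.
\]
\end{lemma}

\begin{proof}
First consider a hook $(a|b)$ of size $p=a+b+1$, a permutation $\tau\in\kS_p$, and $x,y\ge0$. Let $N_i$ be the number of $\tau$-invariant sets of size $i$. In terms of complete and elementary symmetric functions,
\[
s_{(a|b)}=\sum_{i\le b}(-1)^{b-i}h_{p-i}e_i=-\sum_{i>b}(-1)^{b-i}h_{p-i}e_i .
\]
By \eqref{eq:ind}, $|\ch^{(a|b)}(\tau)|$ is at most both $\sum_{i\le b}N_i$ and $\sum_{i>b}N_i$. The inequality $x^{a+1}y^b\le x^{p-i}y^i$ holds for all $i\le b$ if $y\le x$, and for all $i>b$ if $y>x$. In either case,
\begin{equation}\label{eq:hook}
|\ch^{(a|b)}(\tau)|\,x^{a+1}y^b\le\sum_iN_i\,x^{p-i}y^i=\prod_{\ell}(x^\ell+y^\ell)^{f_\ell(\tau)}.
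\end{equation}

Now expand Giambelli's determinant, and evaluate the term indexed by $\pi\in\kS_\delta$ with \eqref{eq:ind}. Apply \eqref{eq:hook} to its $i$-th factor, with $x=z_i$ and $y=z_{\delta+\pi(i)}$. Dropping the constraints on the sizes $|A_i|$ lets each cycle of $\sigma$ choose its block freely, and the sum becomes $\prod_\ell(\sum_jz_j^\ell)^{f_\ell}$. There are $\delta!$ choices of $\pi$.
\end{proof}

\subsection{Character bounds}

\begin{proposition}\label{prop:master}
There is a universal constant $C_0\ge1$ such that the following holds for large $n$. If $r\ge1$, $2G(\sigma)\le R\le n$ and $v=\ln(n/R)/\ln n$, then
\[
|\ch^\lambda(\sigma)|\le(e^{C_0}R)^L\Bigl(1+\frac{C_0L\,r^{-v/8}}R\Bigr)^{f}.
\]
\end{proposition}

\begin{proof}
Let $s=\ln R/\ln n$, and take $z_j=(m_j/n)^s$ in Lemma~\ref{lem:gf}. This gives
\[
|\ch^\lambda(\sigma)|\le\delta!\,e^{s\cH}\prod_\ell P(s\ell)^{f_\ell}.
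\]
By Lemma~\ref{lem:ent}, $\delta!\,e^{s\cH}\le e^{CL}R^L$. We have $P(s\ell)\le1$ if $s\ell\ge1$, and $P(s\ell)\le1+2LR^{-\ell}$ otherwise, by Lemma~\ref{lem:P}. Since $f_\ell R^{-\ell}\le2^{-\ell}$ for $\ell\ge2$, these lengths contribute at most $e^L$. For $\ell=1$ we use the second bound in Lemma~\ref{lem:P}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:all}]
Write $M=M(\sigma)\ge1$. Since $\alpha(\sigma)\le1$, the upper bound is trivial if $n$ is bounded or $2M>n$. Otherwise, Proposition~\ref{prop:master} with $R=2M$ gives $|\ch^\lambda(\sigma)|\le(2e^{3C_0/2}M)^L$, as required.

For the lower bound, let $R=n^{\alpha(\sigma)}\ge1$. Let $e_j$ and $p_j$ be the elementary symmetric functions and power sums of the eigenvalues of $\sigma$ in $[n-1,1]$. For $j<n$, the $j$-th exterior power of this representation is $[n-j,1^j]$, which has dimension at most $n^j$. Thus $|e_j|\le R^j$ for all $j$. Newton's identities give
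\[
|p_\ell|\le\ell R^\ell+\sum_{j=1}^{\ell-1}R^j|p_{\ell-j}|,
\]
so $|p_\ell|\le(2^\ell-1)R^\ell$ by induction. Hence $f_\ell\le f_1(\sigma^\ell)=p_\ell+1\le(2R)^\ell$ for every $\ell$.
\end{proof}

\section{Bounds for low-level representations}\label{s:low}

For $\sigma\neq\mathrm{Id}$ with $f\ge1$, write $G=G(\sigma)\le\sqrt k$ and set
\[
u=\frac{\ln(n/f)}{\ln n},\qquad\Delta=\frac{G^2}{f^2}+\frac k{fn}\le\frac{2k}{f^2}.
\]
Estimates close to the following one appear in \cite{OTT}, and for fixed $r$ in \cite{Tey26a}.

\begin{lemma}\label{lem:low}
If $r\ge1$ and $f\ge8rG$, then $\chi^\lambda(\sigma)=(f/n)^r(1+O(r^2\Delta))$, with a universal implied constant. Consequently,
\begin{equation}\label{eq:low}
|\chi^\lambda(\sigma)|\le(f/n)^L\exp\Bigl(-\frac u2\ln(r!)+Cr^2\Delta\Bigr).
\end{equation}
\end{lemma}

\begin{proof}
Let $w_j=d_{\nu/[1^j]}/d_\nu\in[0,1]$, so that $w_0=1$, and set
\[
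q(x)=\sum_{j=0}^r\frac{(-1)^jw_j\,r^{\downarrow j}}{(x-r+1)\cdots(x-r+j)}.
\]
For $x\ge8r$ we have $|q(x)-1|\le1/6$ and $q'(x)=O(r/x^2)$. In \eqref{eq:row}, the sets $A$ that consist of fixed points contribute $d_\nu\binom frq(f)$. In particular $d_\lambda=d_\nu\binom nrq(n)$.

Let $N_i$ be the number of invariant sets of size $i$ inside the support of $\sigma$. Then $N_1=0$ and
\[
\sum_iN_i(2G)^{-i}=\prod_{\ell\ge2}\bigl(1+(2G)^{-\ell}\bigr)^{f_\ell}\le2.
\]
Since $\binom f{r-i}\le\binom fr(2r/f)^i$, the remaining sets $A$ contribute in absolute value at most
\[
d_\nu\binom fr\sum_{j\ge0}\sum_{i\ge2}2(2G)^i\Bigl(\frac{2r}f\Bigr)^{i+j}=d_\nu\binom fr\,O\Bigl(\frac{r^2G^2}{f^2}\Bigr).
\]
Finally, $1/f-1/n=k/(fn)$. Hence $q(f)/q(n)=1+O(r\Delta)$, and $\binom fr/\binom nr$ lies between $(f/n)^r(1-Cr^2\Delta)$ and $(f/n)^r$. This proves the first claim. The second follows from $r\ge L+\ln(r!)/(2\ln n)$.
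\end{proof}

We shall compare $\Delta$ with $u$. Suppose that $f\ge KG$ with $K\ge1$, and that $n$ is large. If $f\le n^{9/10}$, then $u\ge1/10$ and $\Delta\le2/K$. In general, $u\ge k/(n\ln n)$. Therefore
\begin{equation}\label{eq:Delta}
\Delta\le\frac{20u}K\quad\text{if }f\le n^{9/10},\qquad\Delta\le\frac u{\sqrt n}\quad\text{if }f>n^{9/10}.
\end{equation}

\section{Bootstrapped and unified character bounds}\label{s:boot}

\subsection{Points that leave and return}

Write $f_1(X_t)=U+W$. Here $U$ counts the points fixed by each of $\sigma_1,\dots,\sigma_t$, and $W$ counts the other fixed points of $X_t$. A given set of $m$ points is fixed pointwise by every $\sigma_i$ with probability
\begin{equation}\label{eq:untouched}
\bigl(f^{\downarrow m}/n^{\downarrow m}\bigr)^t\le(f/n)^{tm}.
\end{equation}

\begin{lemma}\label{lem:return}
Fix $B\ge1$ and $\varepsilon\in(0,1)$. There is $c=c(B,\varepsilon)>0$ such that, for large $n$ and $kt\le Bn$, we have $\bbP(W\ge\varepsilon n)\le e^{-cn\ln n}$.
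\end{lemma}

\begin{proof}
The trajectory of a point $x$ is $(X_i(x))_{0\le i\le t}$. All trajectories together make $kt$ moves. Let $D=2B/\varepsilon$. Call $x$ \emph{good} if its trajectory makes between $1$ and $D$ moves and ends at $x$. A good trajectory visits at most $D$ points. If $W\ge\varepsilon n$, then at least $\varepsilon n/2$ points are good.

Fix a set $A$ of size $\lceil\varepsilon n/2\rceil$. In each round, reveal the trajectory of the smallest $x\in A$ not visited in an earlier round, and stop if $x$ is not good. During the first $J=\lfloor\varepsilon n/(4D)\rfloor$ rounds, the set $\Omega$ of points unvisited in earlier rounds misses at most $\varepsilon n/4$ points. In particular it meets $A$.

Condition on the earlier rounds, and on the trajectory of $x$ up to its first move, say to $y\ne x$ at time $i$. The conditional law of $(\sigma_{i+1},\dots,\sigma_t)$ is invariant under simultaneous conjugation by permutations of $\Omega\setminus\{y\}$. So the trajectory is equally likely to end at each point of this set, and it ends at $x$ with probability at most $2/n$.

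All points of $A$ are therefore good with probability at most $(2/n)^J$. There are at most $2^n$ choices of $A$.
\end{proof}

\subsection{Unified character bounds}

\begin{proposition}\label{prop:gain}
For every $A>0$ there exist $K$ and $r_0$ such that, if $\sigma\ne\mathrm{Id}$, $f\ge KG$ and $r\ge r_0$, then
\[
|\chi^\lambda(\sigma)|\le(f/n)^Le^{-AuL}.
\]
\end{proposition}

\begin{proof}
Let $B=e^{A+C_0+1}$ and $K=2B$. Choose $\theta\in(0,1/2)$ so small that
\[
\theta^{-1/80}\ge C_0B\qquad\text{and}\qquad2e^{3C_0}\theta^{80/79-1.01}\le1.
\]
Then take $r_0$ large. Since $n\ge r_0$, we may assume that $n$ is large too.

\medskip
\noindent\fbox{$f\le n^{9/10}$, or both $f\le\theta n$ and $r\ge n^{1/10}$}

\smallskip
\noindent In this case $r^{u/8}\ge\min(r_0,1/\theta)^{1/80}\ge C_0B$. Apply Proposition~\ref{prop:master} with $R=f/B$, for which $v\ge u$. We get
\[
|\ch^\lambda(\sigma)|\le(fe^{-A-1})^L\exp\bigl(C_0BLr^{-u/8}\bigr)\le(fe^{-A})^L.
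\]
Divide by $d_\lambda=n^L$ and use $u\le1$.

\medskip
\noindent\fbox{$f>n^{9/10}$ and $r<n^{1/10}$}

\smallskip
\noindent Lemma~\ref{lem:low} applies, and $Cr^2\Delta\le u$ by \eqref{eq:Delta}. We conclude because $\frac12\ln(r!)-1\ge Ar\ge AL$ for $r\ge r_0$.

\medskip
\noindent\fbox{$f>\theta n$ and $r\ge n^{1/10}$}

\smallskip
\noindent Run the walk on the class of $\sigma$ up to the first $t$ such that $\vartheta:=(f/n)^t\le\theta$. Then $\vartheta>\theta^2$ and $kt\le nt\ln(n/f)\le2n\ln(1/\theta)$.

Let $\rho=\vartheta^{80/79}$ and $R=\rho n\ge2\sqrt n$. Then $r^{-v/8}\le\rho^{1/80}$. So Proposition~\ref{prop:master} gives, for \emph{every} $\tau\in\kS_n$,
\[
|\chi^\lambda(\tau)|\le(e^{C_0}\rho)^L(1+y)^{f_1(\tau)},\qquad y=\frac{C_0L}{\vartheta n}.
\]
By \eqref{eq:untouched}, $\bbE(1+y)^U\le(1+\vartheta y)^n\le e^{C_0L}$. Also $(1+y)^{\theta^2n}\le e^{C_0L}$. Schur's lemma gives $\chi^\lambda(\sigma)^t=\bbE\,\chi^\lambda(X_t)$, so
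\[
|\chi^\lambda(\sigma)|^t\le\bbP(W\ge\theta^2n)+(e^{3C_0}\rho)^L\le(2e^{3C_0}\rho)^L\le\vartheta^{1.01L}.
\]
The middle inequality uses Lemma~\ref{lem:return}, the bounds $1\le L\le n$, and the fact that $\rho$ is bounded below. Thus $|\chi^\lambda(\sigma)|\le(f/n)^Le^{-0.01\,uL\ln n}$, which suffices for large $n$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:exact}(a)]
We may assume $\sigma\ne\mathrm{Id}$. Let $\gamma=\ln(f-1)/\ln(n-1)$. We have
\[
(1-\gamma)\ln n=\frac{\ln n}{\ln(n-1)}\Bigl(\ln\frac nf+\ln\Bigl(1+\frac k{n(f-1)}\Bigr)\Bigr)
\]
and $\ln(n/f)\le k/f$. Therefore
\begin{equation}\label{eq:gamma}
(f/n)^Le^{-C\Delta L}\le d_\lambda^{\gamma-1}\le(f/n)^L.
\end{equation}
The upper bound shows that \eqref{eq:exact} implies the bound on $\chi^\lambda$ stated in the theorem.

It remains to prove $|\chi^\lambda(\sigma)|\le d_\lambda^{\gamma-1}$, which is an equality at levels $0$ and $1$. Take $K$ and $r_0$ from Proposition~\ref{prop:gain} with $A=1$, and let $K_0\ge\max(K,8r_0)$ be large. Since $n\ge f\ge K_0$, \eqref{eq:Delta} gives $\Delta\le20u/\sqrt{K_0}$.

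For $r\ge r_0$, the claim follows from Proposition~\ref{prop:gain} and \eqref{eq:gamma}, once $C\Delta\le u$. For $2\le r<r_0$, it follows from \eqref{eq:low} and \eqref{eq:gamma}, once $2Cr_0^2\Delta\le\frac u2\ln2$. Both conditions hold when $K_0$ is large enough.
\end{proof}

\section{Bounds at the critical scale}\label{s:crit}

We now consider $f=O(\sqrt n)$. Fixed points and $2$-cycles compete at this scale, and we can no longer afford an unspecified factor $C^L$.

\subsection{Large levels}

\begin{proposition}\label{prop:window}
Fix $K>0$ and $\eta\in[0,1)$. As $r\to\infty$, uniformly over $n$, over $\lambda\vdash n$ of level $r$, and over $\sigma\in\kS_n$ with $f\le K\sqrt n$ and $2f_2\le(1-\eta)n$,
\[
|\ch^\lambda(\sigma)|\le\sqrt{d_\lambda}\,\exp\Bigl(-\frac{\eta L}{200}+o(L)\Bigr).
\]
\end{proposition}

\begin{proof}
Constants in this proof may depend on $K$ and $\eta$, and $L,r,\delta$ always refer to $\lambda$. By Lemma~\ref{lem:ent}, $r^{3/4}=o(L)$. Every subdiagram of $\lambda$ has at most $r$ boxes outside its first row. Hence there are $e^{o(L)}$ subdiagrams of any given size.

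\medskip
\noindent\emph{Step 1: for $\mu\subset\lambda$ of size $2m$, we have $|\ch^\mu(2^m)|\le e^{o(L)}\sqrt{d_\mu}$.}

If $2m\le r^2$, this is \eqref{eq:FL}. Otherwise, write $\mu=[2m-s,\omega]$ with $s\le r$. By \eqref{eq:row}, \eqref{eq:FL} and $\binom mi^2\le\binom{2m}{2i}$,
\[
|\ch^\mu(2^m)|\le\sum_i\sum_{\zeta\subset\omega,\ |\zeta|=2i}\binom mi|\ch^\zeta(2^i)|\le e^{o(L)}\sqrt{\binom{2m}sd_\omega}.
\]
Since $s^2\le2m$, we have $\binom{2m}s\le C\binom{2m-s}s$. The claim follows from \eqref{eq:dbounds}.

\medskip
\noindent\emph{Step 2: for $\kappa\subset\xi\subset\lambda$, the Littlewood--Richardson coefficients satisfy $\sum_\mu c^\xi_{\mu\kappa}\le e^{o(L)}d_\kappa^{1/20}$.}

Consider a diagram with at most $r$ boxes and $p\ge1$ corners. Let $t_1,\dots,t_p$ be the successive non-zero differences of its row lengths, so that $\sum_iit_i\le r$. By the inequality of arithmetic and geometric means, its number of removable horizontal strips is
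\[
\prod_i(t_i+1)\le\frac{2^p(r/p)^p}{p!}\le\Bigl(\frac{2er}{p^2}\Bigr)^p\le\exp\bigl(Cp^{1/2}r^{1/4}\bigr).
\]
The same bound holds for vertical strips, by transposition.

A strip of prescribed size in a subdiagram of $\lambda$ is determined by its part outside the first row. The diagram formed by the other rows has at most $r$ boxes and at most $2\delta\le C\sqrt L$ corners. So there are at most $e^S$ such strips, where $S=C(Lr)^{1/4}$.

Let $j$ be the diagonal length of $\kappa$. Build $\kappa$ by adding its arms (with the diagonal boxes) and its legs alternately. By Pieri's rule, $s_\kappa$ occurs in a product of $2j$ complete or elementary symmetric functions. By Pieri's rule again, $\sum_\mu c^\xi_{\mu\kappa}\le e^{2jS}$.

If $j\le r^{1/4}$, then $jS=O(r^{3/4})=o(L)$. Otherwise, note that $\kappa$ contains a $j\times j$ square, whose mean hook length is $j$. Thus $d_\kappa\ge(j^2)!/j^{j^2}\ge(j/e)^{j^2}$, and
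\[
2jS-\tfrac1{20}\ln d_\kappa\le2jS-cj^2\ln r\le\frac{CS^2}{\ln r}\le\frac{CL}{\sqrt{\ln r}}.
\]
The last inequality uses $r\le CL\ln r$.

\medskip
\noindent\emph{Step 3: the support of $\sigma$.}

Let $\sigma^*\in\kS_k$ be $\sigma$ without its fixed points, and let $\sigma'$ be $\sigma^*$ without its $2$-cycles. Let $\beta=\frac12-\frac\eta{200\ln n}$. We claim that
\begin{equation}\label{eq:support}
|\ch^\xi(\sigma^*)|\le e^{o(L)}d_\xi^{\beta}\qquad\text{for all }\xi\subset\lambda\text{ with }|\xi|=k.
\end{equation}
Restriction to a Young subgroup gives
\[
\ch^\xi(\sigma^*)=\sum_{\mu,\kappa}c^\xi_{\mu\kappa}\ch^\mu(2^{f_2})\ch^\kappa(\sigma'),\qquad|\kappa|=k-2f_2.
\]
All cycles of $\sigma'$ have length at least $3$, so $|\ch^\kappa(\sigma')|\le Cd_\kappa^{2/5}$ by Theorem~\ref{thm:all}. Moreover $d_\mu\le d_{\xi/\kappa}$ whenever $c^\xi_{\mu\kappa}>0$. By Steps 1 and 2 and $d_\kappa d_{\xi/\kappa}\le d_\xi$,
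\[
|\ch^\xi(\sigma^*)|\le e^{o(L)}\max_\kappa d_\kappa^{9/20}d_{\xi/\kappa}^{1/2}\le e^{o(L)}\sqrt{d_\xi}\,\max_\kappa\Bigl(\frac{d_{\xi/\kappa}}{d_\xi}\Bigr)^{1/20}.
\]
This proves \eqref{eq:support} when $\eta=0$.

Suppose $\eta>0$, and let $s=\lfloor\eta n/4\rfloor$. For large $n$ we have $s\le\min(|\kappa|,k/2)$. Choose $\kappa_0\subset\kappa$ of size $s$, and let $\tau$ be uniform in $\kS_s\subset\kS_k$. The branching rule, orthonormality of characters and the Cauchy--Schwarz inequality give
\[
\frac{d_{\xi/\kappa}}{d_\xi}\le\frac{d_{\xi/\kappa_0}}{d_\xi}=\bbE\bigl[\ch^{\kappa_0}(\tau)\chi^\xi(\tau)\bigr]\le\bbE\bigl[\chi^\xi(\tau)^2\bigr]^{1/2}.
\]
Except with probability at most $1/\lceil s/2\rceil!=e^{-\omega(n)}$, the permutation $\tau$ moves at least $s/2$ points. In that case Theorem~\ref{thm:exact}(a), applied in $\kS_k$, gives $|\chi^\xi(\tau)|\le d_\xi^{-\eta/(10\ln n)}$. Since $d_\xi^{1/\ln n}\le e^n$, the exceptional event is negligible. We obtain $d_{\xi/\kappa}/d_\xi\le2d_\xi^{-\eta/(10\ln n)}$, which proves \eqref{eq:support}.

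\medskip
\noindent\emph{Step 4: the fixed points.}

Let $\xi\subset\lambda$ have size $m\ge n/2$. The numbers $d_{\xi\setminus x}/d_\xi$, indexed by the corners $x$ of $\xi$, sum to $1$. By the hook length formula, the first row has weight at least $(\xi_1-\xi_2)/m\ge1-2r/m$, where this weight is $0$ if the row has no corner. The other corners therefore have total weight at most $4r/n$, and there are at most $\sqrt{2r}$ of them. By concavity,
\[
\sum_x\Bigl(\frac{d_{\xi\setminus x}}{d_\xi}\Bigr)^\beta\le1+(2r)^{(1-\beta)/2}\Bigl(\frac{4r}n\Bigr)^\beta\le1+\frac{Cr^{3/4}}{\sqrt n}.
\]
Iterating this $f\le K\sqrt n$ times gives $\sum_{|\xi|=k}d_{\lambda/\xi}\,d_\xi^\beta\le e^{Cr^{3/4}}d_\lambda^\beta$. The branching rule $\ch^\lambda(\sigma)=\sum_\xi d_{\lambda/\xi}\ch^\xi(\sigma^*)$ and \eqref{eq:support} finish the proof.
\end{proof}

\subsection{Bounded levels}

For $\nu\vdash r$, define
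\[
S_\nu(y)=\sum_{0\le j\le r/2}\frac{\ch^\nu(2^j1^{r-2j})}{(r-2j)!\,2^jj!}\,y^j .
\]
This is the Schur function $s_\nu$ evaluated at $p_1=1$, $p_2=y$, and $p_\ell=0$ for $\ell\ge3$.

Fix $\nu$ and suppose that $f\asymp\sqrt n$. There are $\prod_\ell\binom{f_\ell}{i_\ell}$ invariant sets made of $i_\ell$ cycles of each length $\ell$. In \eqref{eq:row}, this number is $o(f^r)$ unless $j=0$ and only cycles of length $1$ and $2$ are used. Hence
\[
\ch^{[n-r,\nu]}(\sigma)=f^r\bigl(S_\nu(2f_2/f^2)+o(1)\bigr).
\]
If $\gamma$ is either $\ln(f-1)/\ln(n-1)$ or $\ln f/\ln n$, then $n^\gamma\sim f$ and $\gamma\to1/2$. So $d_{[n-r,\nu]}^\gamma\sim f^r/\sqrt{H_\nu}$, and
\begin{equation}\label{eq:ratio}
\frac{\ch^{[n-r,\nu]}(\sigma)}{d_{[n-r,\nu]}^{\gamma}}=A_\nu(2f_2/f^2)+o(1),\qquad\text{where }A_\nu=\sqrt{H_\nu}\,S_\nu .
\end{equation}
For instance, $A_{[2]}(y)=(1+y)/\sqrt2$, which equals $1$ at $y_*=\sqrt2-1=c_*^{-2}$. We now show that no other diagram does worse.

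\begin{lemma}\label{lem:schur}
For every diagram $\nu$ and every complex $y$ with $|y|\le y_*$, we have $|A_\nu(y)|\le1$. The inequality is strict if $|\nu|\ge2$ and $|y|<y_*$.
\end{lemma}

\begin{proof}
The second claim follows from the first by the maximum principle, since $A_\nu(0)=H_\nu^{-1/2}<1$. We prove the first by induction on $r=|\nu|$. It is clear for $\nu=\emptyset$. It is also clear for $\nu=[2,2]$, where $A_\nu(y)=(1+3y^2)/\sqrt{12}$. Let $\nu$ be any other diagram.

Write $r=(r-2j)+2j$ in the definition of $S_\nu$. The Murnaghan--Nakayama rule gives
\[
rS_\nu=\sum_xS_{\nu\setminus x}+y\sum_D\pm S_{\nu\setminus D},
\]
where $x$ ranges over corners and $D$ over removable dominoes. Each such domino contains exactly one corner. Put
\[
w_x=\frac{H_\nu}{H_{\nu\setminus x}},\qquad\varphi_x=\sqrt{w_x}+y_*\sum_{D\ni x}\sqrt{\frac{H_\nu}{H_{\nu\setminus D}}}.
\]
By induction $r|A_\nu(y)|\le\sum_x\varphi_x$, and by the branching rule $\sum_xw_x=r$. So it suffices to prove $\sum_x\varphi_x\le\sum_xw_x$.

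Fix a corner $x$. Then $w_x=XY$, where $X$ and $Y$ are the products of $h/(h-1)$ over the hook lengths $h$ of the other boxes in the row and in the column of $x$, respectively. The horizontal domino $D\ni x$ is removable exactly when $h=2$ occurs in the row. In that case $X\ge2$ and $H_{\nu\setminus x}/H_{\nu\setminus D}=X'Y'$, where
\[
X'=\prod_{\text{row},\ h\ge3}\frac{h-1}{h-2},\qquad Y'=\prod_{\text{column}}\frac{h+1}h .
\]
We have $Y'/Y=\prod(1-h^{-2})\le1$. This ratio is at most $3/4$ if the vertical domino is also removable.

We also have $X'\le X-1$. To see this, insert the hook lengths of the row, which are distinct, in increasing order, starting from $X=2$ and $X'=1$. When $h$ is inserted, the current $X$ is at most $h-1$ by telescoping. This gives $(X-1)\frac{h-1}{h-2}\le X\frac h{h-1}-1$, as needed.

The symmetric statements hold for vertical dominoes. There are now three cases.
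\begin{itemize}
\item If $x$ lies in no removable domino, then $\varphi_x=\sqrt{w_x}\le w_x$.
\item If $x$ lies in exactly one, say the horizontal one, then
\[
\frac{\varphi_x}{w_x}\le X^{-1/2}+y_*\sqrt{1-1/X}\le\frac{1+y_*}{\sqrt2}=1,
\]
since the middle expression decreases for $X\ge2$.
\item If $x$ lies in two, then $w_x\ge4$. With $z=w_x^{-1/2}\le\frac12(1/X+1/Y)$, concavity gives
\[
\frac{\varphi_x}{w_x}\le z+\frac{\sqrt3}2y_*\bigl(\sqrt{1-1/X}+\sqrt{1-1/Y}\bigr)\le\psi(z):=z+\sqrt3\,y_*\sqrt{1-z}.
\]
\end{itemize}
The function $\psi$ increases on $[0,1/2]$, and
\[
\psi(1/2)<1.01,\qquad\psi\bigl(\sqrt{2/9}\bigr)<1,\qquad\psi(1/\sqrt7)<0.95.
\]
Call $x$ \emph{bad} if it lies in two removable dominoes and $w_x<9/2$. Only bad corners can have $\varphi_x>w_x$, and for them $\varphi_x-w_x<0.045$. On the other hand, every corner with $w_x\ge7$ has $w_x-\varphi_x\ge0.35$. This follows from the bound on $\psi(1/\sqrt7)$ in the third case, and from $1/\sqrt7+y_*<0.95$ in the other two.

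Let $x$ be a bad corner, in row $i$ and column $j$. Since $\nu\ne[2,2]$, we may assume by symmetry that $j\ge3$. As $Y\ge2$, we have $X<9/4$. So the box $(i,j-2)$ has hook length at least $10$, and hence leg length at least $7$. Column $j-1$ has height $i$. The last box of column $j-2$ is therefore a corner $x'$, adjacent to $x$ in the list of corners. Its column contains the hook lengths $2,\dots,7$, so $w_{x'}\ge7$.

Each corner is adjacent to at most two others, and $2\times0.045<0.35$. Hence $\sum_x\varphi_x\le\sum_xw_x$.
\end{proof}

\subsection{The sharp threshold}

\begin{proof}[End of the proof of Theorem~\ref{thm:exact}]
Since $G\le\sqrt n$, part (a) lets us assume $(c_*+\varepsilon)\sqrt n\le f\le K_0\sqrt n$. Let $\gamma=\ln(f-1)/\ln(n-1)$. For large $n$ we have $n^\gamma\ge f-1\ge\frac32\sqrt n$, that is, $d_\lambda^\gamma\ge(3/2)^L\sqrt{d_\lambda}$.

By Proposition~\ref{prop:window} with $\eta=0$, there is a constant $r_1$ such that $|\ch^\lambda(\sigma)|\le d_\lambda^\gamma$ for all $r\ge r_1$. For the finitely many $\nu$ with $2\le|\nu|<r_1$, the same bound holds for large $n$ by \eqref{eq:ratio} and Lemma~\ref{lem:schur}, because $2f_2/f^2\le(c_*+\varepsilon)^{-2}<y_*$. Levels $0$ and $1$ give equality. This proves (b).

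For an involution with $f\sim x\sqrt n$ and $\nu=[2]$, the ratio \eqref{eq:ratio} tends to $(1+x^{-2})/\sqrt2$. This exceeds $1$ when $x<c_*$.
\end{proof}

\section{Cutoff for conjugacy invariant random walks}

\subsection{Truncating the Fourier expansion}

We follow the truncation method of \cite{Tey20}. Let $c_\lambda=d_\lambda\chi^\lambda(\cC)^t$. Fourier inversion gives $g=\frac12\sum_{\lambda\vdash n}c_\lambda\ch^\lambda$. The terms $\lambda$ and $\lambda'$ agree on $\kE$ and cancel outside it. For fixed $s$ and large $n$, put
\[
g_s=\sum_{|\nu|\le s}c_{[n-|\nu|,\nu]}\ch^{[n-|\nu|,\nu]}.
\]
By \eqref{eq:row}, $g_s$ is a function of the numbers of cycles of lengths $1,\dots,s$. By Parseval's identity, $\|g-g_s\|_2^2$ is at most the sum of $c_\lambda^2$ over diagrams with $\lambda_1\ge\lambda_1'$ and $r>s$.

Suppose that, for some $c>0$ and $r_0$,
\begin{equation}\label{eq:decay}
|c_\lambda|\le e^{-cL}\qquad\text{for all }r\ge r_0\text{ and all large }n.
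\end{equation}
There are $e^{O(\sqrt r)}$ diagrams of level $r$, and $L$ is at least of order $r/\ln(2r)$ by Lemma~\ref{lem:ent}. Hence
\begin{equation}\label{eq:tail}
\lim_{s\to\infty}\limsup_{n\to\infty}\|g-g_s\|_2=0 .
\end{equation}

Recall also that the cycle counts of a uniform element of $\kE$ converge to $\Pi_{0,0}$, in finite-dimensional distributions and in moments. Indeed, the alternating group is $(n-2)$-transitive, so for large $n$ each joint moment is the same as for a uniform permutation.

\subsection{Short cycles after two steps}

The next proof is the method of moments on coloured graphs, as in \cite{BG,KM}.

\begin{lemma}\label{lem:two}
If $f^2/n\to a<\infty$ and $2f_2/n\to b$, then $(f_\ell(X_2))_{\ell\ge1}$ converges to $\Pi_{a,b}$ in finite-dimensional distributions.
\end{lemma}

\begin{proof}
Draw an edge of colour $i$ from each $x$ to $\sigma_i(x)$, for $i=1,2$. An $\ell$-cycle of $X_2$ gives a closed walk of $2\ell$ edges with alternating colours. Let $\Gamma$ be a fixed graph that can occur as the union of the walks of finitely many distinct cycles.

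Call a vertex of $\Gamma$ \emph{double} if it has outgoing edges of both colours. If there are $D$ double vertices, then $\Gamma$ has $D$ more edges than vertices. Each colour class is a disjoint union of paths and cycles, and these cycles pass only through double vertices.

An embedding of a colour class in the graph of a fixed element of $\cC$ is determined by the image of one vertex per component. So $\sigma_i$ contains a given labelled colour class with $p$ edges with probability $O(n^{-p}\prod f_\ell)$. The product has one factor $f_\ell$ for each cycle of the class, $\ell$ being its length. The expected number of copies of $\Gamma$ is thus $O(n^{-D}\prod f_\ell)$, where the product is now over monochromatic cycles of total length at most $2D$.

We have $f_\ell=O(n^{\ell/2})$ for all $\ell$, and $f_\ell=o(n^{\ell/2})$ for $\ell\ge3$. The expectation is therefore $o(1)$ unless every double vertex lies, in both colours, on a cycle of length at most $2$. In that case the neighbours of a double vertex are double, and each component of $\Gamma$ is one of the following:
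\begin{itemize}
\item a simple alternating cycle with $2\ell$ vertices;
\item a \emph{ring} of $2\ell$ vertices joined by $2$-cycles of alternating colours, which carries two $\ell$-cycles of $X_2$;
\item a \emph{chain} of $\ell$ vertices joined by $2$-cycles of alternating colours and closed by a loop at each end, which carries one $\ell$-cycle of $X_2$.
\end{itemize}

In the random graph, let $N_\ell^{(1)}$ count the simple alternating cycles with $2\ell$ vertices that are not part of a ring. Let $N_\ell^{(2)}$ and $N_\ell^{(3)}$ count the rings and the chains. By the above, $f_\ell(X_2)=N_\ell^{(1)}+2N_\ell^{(2)}+N_\ell^{(3)}$ with probability tending to $1$. Also by the above, tuples of distinct structures that are not vertex-disjoint contribute $o(1)$ to the joint factorial moments of these counts.

Counting embeddings again, $\sigma_i$ contains $p$ given loops, $q$ given $2$-cycles, and $m$ given edges that lie in no $2$-cycle, all vertex-disjoint, with probability
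\[
n^{-p/2-q-m}\bigl(a^{p/2}b^q(1-b)^m+o(1)\bigr).
\]
This is asymptotically multiplicative. So the joint factorial moments converge to those of independent Poisson variables. Dividing by the symmetries of each structure, the means of $N_\ell^{(1)}$, $N_\ell^{(2)}$ and $N_\ell^{(3)}$ tend to $(1-b^{2\ell})/\ell$, $b^{2\ell}/(2\ell)$ and $ab^{\ell-1}$.
\end{proof}

\subsection{Limit profiles}

\begin{proof}[Proof of Theorem~\ref{thm:mix}]
(a) By \eqref{eq:untouched}, $U$ has mean $a_n$ and variance at most $a_n$. So $f_1(X_t)\to\infty$ in probability, whereas the number of fixed points of a uniform element of $\kE$ is tight. There is thus an event $B$ with $\bbP(X_t\in B)\to1$ and $|B|/|\kE|\to0$. Both claims follow, the second by the Cauchy--Schwarz inequality.

\medskip
(b) We first prove \eqref{eq:decay}, together with
\begin{equation}\label{eq:coef}
c_{[n-r,\nu]}\to\frac{a^r}{H_\nu}\qquad\text{for each fixed }\nu\vdash r\ge1.
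\end{equation}
By passing to subsequences, we may assume that $f\le n^{3/5}$ for all $n$, or that $f>n^{3/5}$ for all $n$.

In the first case $a=0$ and $M(\sigma)\le n^{3/5}$ for $\sigma\in\cC$. Since $t\ge3$, Theorem~\ref{thm:all} gives $|c_\lambda|\le d_\lambda^{-1/6}$ for large $n$. This proves both claims.

In the second case $f/G\to\infty$. Proposition~\ref{prop:gain} gives $|c_\lambda|\le(a_ne^{-Aut})^L$ for $r\ge r_0$. Here $ut=1-\ln a_n/\ln n\ge1/2$ for large $n$, so a large $A$ gives \eqref{eq:decay}. If $a=0$, then \eqref{eq:coef} follows from the bound $|c_\lambda|\le a_n^L$ of Theorem~\ref{thm:exact}. If $a>0$, it follows from Lemma~\ref{lem:low}, because
\[
t\Delta\le\frac{2tk}{f^2}\le\frac{2n\ln(n/a_n)}{f^2}\to0 .
\]

Next we identify the limit. Restricting the regular representation of $\kS_r$ to $\kS_j\times\kS_{r-j}$ shows that $\sum_{\nu\vdash r}d_\nu\ch^{\nu/[1^j]}$ is $\binom rj$ times the regular character of $\kS_{r-j}$. So \eqref{eq:row} gives the identity of \cite{Tey20},
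\[
\sum_{\nu\vdash r}d_\nu\ch^{[n-r,\nu]}(\pi)=Q_r(f_1(\pi)),\qquad Q_r(x)=\sum_{j=0}^r(-1)^j\binom rjx^{\downarrow(r-j)}.
\]
By \eqref{eq:coef}, $\|g_s-\sum_{r\le s}a^rQ_r(f_1)/r!\|_2\to0$ for each $s$.

The $Q_r$ are the Charlier polynomials. They are orthogonal for $\Poiss(1)$, with squared norms $r!$. The series $\sum_ra^rQ_r(x)/r!$ converges, pointwise and in $L^2(\Poiss(1))$, to $e^{-a}(1+a)^x$. This function is the density of $\Poiss(1+a)$ with respect to $\Poiss(1)$, and its second moment is $e^{a^2}$. Let $n\to\infty$ and then $s\to\infty$. Both limits follow from \eqref{eq:tail}.

\medskip
(c) Let $T_{n,s}$ be the total variation distance between the laws of $(f_1,\dots,f_s)$ for $X_2$ and for a uniform element of $\kE$. By Lemma~\ref{lem:two}, $T_{n,s}$ converges as $n\to\infty$. Its limit increases, as $s\to\infty$, to $T=\dtv(\Pi_{a,b},\Pi_{0,0})$. Since $g_s$ is a function of $(f_1,\dots,f_s)$,
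\[
T_{n,s}\le\dtv(\cC,2)\le T_{n,s}+\|g-g_s\|_2 .
\]
If $b<1$, apply Proposition~\ref{prop:window} with $\eta=(1-b)/2$. It gives \eqref{eq:decay} for $c_\lambda=\ch^\lambda(\cC)^2/d_\lambda$, and we conclude by \eqref{eq:tail}.

If $b=1$, the lower bound suffices, because $T=1$. Indeed, under $\Pi_{0,0}$, almost surely infinitely many $Y_\ell$ equal $1$, and the set $\{\ell:Y_\ell\ne0\}$ has density $0$. Under $\Pi_{0,1}$ every $Y_\ell$ is even. Under $\Pi_{a,1}$ with $a>0$, that set has density $1-e^{-a}$ almost surely.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:mix}]
(a) At time $\lfloor(1-\varepsilon)t_\cC\rfloor$ we have $a_n\ge n^\varepsilon$. At time $t=\lceil(1+\varepsilon)t_\cC\rceil$ we have $a_n\le n^{-\varepsilon}$, and $t\ge3$ because $t_\cC\ge2$. Apply Theorem~\ref{thm:mix}(a) and (b).

(b) Pass to a subsequence along which $f^2/n\to a\in[0,\infty]$ and $2f_2/n\to b$. If $a=\infty$, the distance tends to $1$. Otherwise, $Y_1$ has mean $1+a$ and variance $1+a+b^2$ under $\Pi_{a,b}$. So $\Pi_{a,b}=\Pi_{0,0}$ if and only if $a=b=0$, and Theorem~\ref{thm:mix}(c) concludes the proof.
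\end{proof}

\end{document}
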